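\documentclass[letterpaper,11pt]{article}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}

\title{Polylogarithmic Hardness of Scheduling on Related Machines\\ and with Communication Delays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unless NP has quasi-polynomial time algorithms, we show that the makespan of precedence constrained jobs on $m$ related machines cannot be approximated within a factor $(\log m)^{1/6-\epsilon}$. The best published algorithm has ratio $O(\log m/\log\log m)$, so the approximability of this classical problem is polylogarithmic. Under the same assumption, scheduling unit jobs on identical machines with a uniform communication delay $c$ cannot be approximated within $(\log c)^{1/10-\epsilon}$.

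Both results come from one theorem on layered acyclic graphs. It is hard to distinguish graphs whose $k$ layers can be processed in a pipeline from graphs in which any two large subsets of consecutive layers are joined by an arc, and the hard instances have size only exponential in a fixed power of $k$. This is a quantitative form of the $k$-partite hypothesis of Bazzi and Norouzi-Fard. The reduction starts from the recent constant-factor hardness of Uniform Sparsest Cut.
\end{abstract}

\section{Introduction}\label{sec:intro}

The difficulty of scheduling under precedence constraints often lies in finding parts of a directed acyclic graph that can be executed side by side. We consider two classical problems of this kind, in which the goal is to minimize the makespan. In \emph{Related Machines} ($Q|\mathrm{prec}|C_{\max}$) there are $m$ machines, and a job takes time equal to its size divided by the speed of its machine. In \emph{Uniform Delays} ($P|\mathrm{prec},p_j=1,c|C_{\max}$) the machines are identical and the jobs have unit length, but a job must wait $c$ time units after the completion of any predecessor that ran on another machine.

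For Related Machines, Jaffe~\cite{Jaffe} gave an $O(\sqrt m)$-approximation. Chudak and Shmoys~\cite{CS} improved the ratio to $O(\log m)$ (see also~\cite{CB}), and Li~\cite{Li} to $O(\log m/\log\log m)$. For Uniform Delays, Davies et al.~\cite{DKRTZ} obtained the ratio $O(\log c\log m)$. The classical lower bounds are $4/3$~\cite{LR} and $5/4$~\cite{HLV}, respectively. Both problems appear on the list of open problems of Schuurman and Woeginger~\cite{SW}, and the first also on that of Williamson and Shmoys~\cite{WS}.

Stronger lower bounds have come from gap problems with a highly structured completeness case. Bansal and Khot~\cite{BK} derived such a problem on bipartite graphs from a variant of the Unique Games Conjecture, and Svensson~\cite{Sv11} used it to rule out ratios below $2$ on identical machines. Svensson~\cite{Sv13} then obtained structured hardness for vertex deletion in acyclic graphs with many layers, and deduced that the deadline version of project scheduling has no constant-factor approximation under the Unique Games Conjecture. In his graphs, a small set of exceptional vertices may simply be deleted. On machines every job must be executed, and an exceptional job delays all its successors. Bazzi and Norouzi-Fard~\cite{BN} identified this obstacle. They formulated a \emph{$k$-partite hypothesis} that would overcome it, and showed that the hypothesis excludes constant ratios for Related Machines. Davies et al.~\cite{DKRSTZ} derived a polylogarithmic bound from a conjecture on scheduling with unique machines, a problem whose hardness was recently studied in~\cite{GRT}.

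We know of no published superconstant lower bound for either problem under a standard complexity assumption. We prove polylogarithmic ones.

\begin{theorem}\label{thm:related}
Let $\epsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\operatorname{polylog} n})$, Related Machines has no polynomial time $(\log m)^{1/6-\epsilon}$-approximation algorithm, with or without preemption.
\end{theorem}

\begin{theorem}\label{thm:delay}
Let $\epsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\operatorname{polylog} n})$, Uniform Delays has no polynomial time $(\log c)^{1/10-\epsilon}$-approximation algorithm, even with an unlimited number of machines.
\end{theorem}

The exponents do not match those of the algorithms. The proofs use one recent result, the hardness of Uniform Sparsest Cut due to OpenAI~\cite{OAI}, in the form stated by Bonnet~\cite{Bonnet}. Both papers are currently preprints. Everything else that we use is a textbook inequality.

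To state the underlying graph problem, call a directed graph \emph{$k$-layered} if its vertices form layers $V_1,\dots,V_k$ of a common size $N$ and every arc goes from some $V_i$ to $V_{i+1}$. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{thm:main}
Fix $\epsilon,\delta\in(0,1)$. Given a 3-CNF formula of size $n$ and integers $k\ge2$ and $q\ge1$, one can construct a $k$-layered graph in deterministic time $2^{O((k^6q^4)^{1+\epsilon}\log n)}$ with the following properties.
\begin{itemize}
\item \emph{(Completeness):} If the formula is satisfiable, the graph is \emph{$q$-sorted}. This means that there are real functions $\lo,\hi$ on the vertices such that, for a uniformly random vertex $w$ of any given layer,
\begin{itemize}
\item[(S1)] every arc $(u,v)$ satisfies $\lo(v)\le\lo(u)$ and $\hi(u)\le\hi(v)$;
\item[(S2)] $|\Pr[\hi(w)\le\theta]-\Phi(\theta)|\le1/q$ for all $\theta$, and $\Pr[\hi(w)\in I]\le|I|$ for every interval $I$ of length $|I|\ge1/k$;
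\item[(S3)] with probability at least $1-1/k^2$, both $0\le\hi(w)-\lo(w)\le1/q$ and $|\hi(w)|\le10\ln k$.
\end{itemize}
\item \emph{(Soundness):} Otherwise the graph is \emph{$\delta$-connected}: for all $i<k$ and all $B\subseteq V_i$, $A\subseteq V_{i+1}$ of size at least $\delta N$, there is an arc from $B$ to $A$.
\end{itemize}
\end{theorem}

Thus, in the completeness case, almost every vertex carries a short interval, the intervals are spread out, and they only grow along arcs. For constant $k$ and $q$ the reduction is polynomial, and cutting $\hi$ at the quantiles of $\Phi$ proves the hypothesis of~\cite{BN}. The main point, however, is the dependence on $k$, which allows polylogarithmically many layers in quasi-polynomial time.

A vertex of our graph is a list of random conjunctions, each of which is rarely true, and its position in the completeness case is essentially the number of true ones. From one layer to the next we add a fixed number of further conjunctions, called \emph{probes}. Two large sets with no arc between them define a bounded distance function. Since it is bounded, it seldom reacts to a probe. A gadget, which we call a \emph{test}, then shows that it almost never reacts to the other conjunctions. So the distance is concentrated, which is absurd. Probes accumulate additively over the layers, and this keeps the size under control.

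We take several ideas from~\cite{OAI}: vertices that are sums of rare conjunctions, the passage from a solution to an order-preserving Boolean response with calibrated means, and the use of entropy to analyze that response. That paper bounds the weight of cut edges, whereas precedence constraints tolerate no violated arc. The probes, the definition of arcs by matchings, and the concentration argument of Section~\ref{sec:layers} address this difference.

Section~\ref{sec:tests} constructs two tests, and Section~\ref{sec:layers} turns any test into a layered graph. We apply this transformation twice: first to obtain a hard graph with two layers, and then to the much more efficient test that this graph provides. Section~\ref{sec:sched} contains the reductions to scheduling.

\section{Preliminaries}\label{sec:prelim}

Every distribution that a reduction outputs is the uniform distribution on an explicit list, in which repetitions are allowed.

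\subsection{Inequalities for Product Measures}

We use the Berry--Esseen, Bernstein, Chernoff and Doob inequalities, and the following two facts (see~\cite{BLM}). The \emph{Efron--Stein inequality} says that if $Y$ is a function of independent random variables, and $Y^{(i)}$ is any function of all but the $i$-th of them, then
\[
\Var Y\le\sum_i\E\,(Y-Y^{(i)})^2 .
\]
Next, let $G\subseteq\Omega^r$ have positive measure under a product measure $\mu^r$. Let $G_i(x)$ be the set of $w\in\Omega$ such that replacing $x_i$ by $w$ gives a point of $G$. Subadditivity of entropy, applied to the indicator of $G$, gives
\begin{equation}\label{eq:ent}
\ln\frac1{\mu^r(G)}\le\sum_{i=1}^r\E\Big[\ln\frac1{\mu(G_i(x))}\;\Big|\;x\in G\Big].
\end{equation}

\subsection{Hardness of Sparsest Cut}

\begin{theorem}[\cite{OAI}, as stated in {\cite[Lemma 3]{Bonnet}}]\label{thm:cut}
Let $\eta=1/40000$. For every integer $h\ge1$ there are a constant $W$ and a polynomial time reduction that maps a 3-CNF formula to a graph $J$ on $n_J\ge 2$ vertices, with nonnegative rational edge weights of total at most $W$, such that:
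\begin{itemize}
\item \emph{(Completeness):} If the formula is satisfiable, some cut of weight at most $1$ has at least $\eta n_J$ vertices on each side.
\item \emph{(Soundness):} Otherwise, the cut defined by any vertex set $S$ has weight at least $h|S|(n_J-|S|)/n_J^2$.
\end{itemize}
\end{theorem}

We need a version in which the measures of the good set are known in advance. Cartesian powers of $J$ were also used in~\cite{Bonnet}.

\begin{lemma}\label{lem:base}
For every integer $h\ge1$ there are a constant $\varphi\le1/100$, with $1/\varphi$ an integer, and a polynomial time reduction that maps a 3-CNF formula to a set $\Omega$, a distribution $\mu$ on $\Omega$, and a symmetric distribution $\nu$ on $\Omega\times\Omega$ with marginal $\lambda$, such that:
\begin{itemize}
\item \emph{(Completeness):} If the formula is satisfiable, some $S\subseteq\Omega$ has $|\mu(S)-\frac12|\le\frac1{400}$, $\lambda(S)=\frac12$ and $\nu(S\times S)\ge\frac{1-\varphi}2$.
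\item \emph{(Soundness):} Otherwise, every $S\subseteq\Omega$ has $\lambda(S)-\nu(S\times S)\ge h\varphi\,\mu(S)(1-\mu(S))$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $d$ with $(1-2\eta)^d\le1/200$ and apply Theorem~\ref{thm:cut} with parameter $8dh$. Round the weights up to multiples of $1/n_J^2$, which adds at most $1$ in total. Add a loop so that the total weight is a fixed even integer $W'\ge200$, and put $\varphi=2/W'$.

Let $\mu$ be uniform on $V(J)^d$. Draw a random pair in $V(J)^d$ as follows. In a uniformly random coordinate, place a randomly oriented edge of $J$ chosen in proportion to its weight. In each other coordinate, place one uniform vertex shared by both members of the pair.

In the completeness case, let $S_0$ consist of the tuples with an odd number of coordinates on a fixed side of the good cut. Then $|\mu(S_0)-\frac12|\le\frac1{400}$, and $S_0$ separates the pair with probability at most $\varphi$. In the soundness case, Efron--Stein bounds $\mu(S)(1-\mu(S))$ by the sum over the coordinates of the expected variance of the indicator of $S$ in that coordinate. Hence every $S$ separates the pair with probability at least $(8h/W')\mu(S)(1-\mu(S))=4h\varphi\,\mu(S)(1-\mu(S))$.

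Finally, let $\Omega$ be two copies of $V(J)^d$. Let $\nu$ draw the pair in a random copy, and keep $\mu$ on the first copy. The quantity $\lambda(S)-\nu(S\times S)$ is half the probability that $S$ separates a pair from $\nu$, which gives soundness. For completeness take $S_0$ in the first copy and its complement in the second.
\end{proof}

\section{Tests}\label{sec:tests}

A \emph{term} is a subset $P$ of a ground set $\Omega$. We regard it as a conjunction, true under $S\subseteq\Omega$ if $P\subseteq S$. A family $\G$ of terms is \emph{down-closed} if $P'\subseteq P\in\G$ implies $P'\in\G$. The family $2^S$ of all terms that are true under $S$ is an example.

\begin{definition}
A \emph{test} consists of distributions $\pi_1,\dots,\pi_s$ on terms, where $s\le3$, and rational numbers $\Lambda\ge1$ and $0<p\le p_j\le1/2$ for $j\le s$. Its \emph{strength} is $\Gamma=\Lambda p/p_1$.
\begin{itemize}
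\item It is \emph{complete} if some $S\subseteq\Omega$ has $\pi_j(2^S)\le p_j$ for all $j$, and $\pi_1(2^S)\ge p$.
\item It is \emph{sound} if every down-closed $\G$ with $\pi_j(\G)\le\Lambda p_j$ for all $j$ has $\pi_1(\G)\le p/\Lambda$.
\end{itemize}
\end{definition}

\subsection{A Test from Sparsest Cut}

\begin{lemma}\label{lem:test1}
For every constant $\Gamma$ there is a polynomial time reduction that maps a 3-CNF formula to a test of strength at least $\Gamma$, with $p$ a constant. The test is complete if the formula is satisfiable and sound otherwise.
\end{lemma}

\subsubsection{Construction}
Apply Lemma~\ref{lem:base} with $h=2^{40}$. Let $r$ be a multiple of $100$ with $2^{r/10}\ge\Gamma$, and let $t=r/(100\varphi)$. A random term \emph{of type $(a,b,c)$} is the union of $a$ pairs from $\nu$, $b$ points from $\lambda$ and $c$ points from $\mu$, all independent. Let $\pi_1,\pi_2,\pi_3$ be the types $(t,0,r)$, $(0,t-1,0)$ and $(0,0,r/2)$, and put
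\[
p=2^{-t-r-r/25},\quad p_1=2^{-t-r+r/25},\quad p_2=2^{-t+1},\quad p_3=2^{-2r/5},\quad\Lambda=2^{r/5}.
\]
The strength is $2^{3r/25}\ge\Gamma$.

\subsubsection{Completeness}
Let $S$ be as in Lemma~\ref{lem:base}. Then
\[
(1-\varphi)^t(1-\tfrac1{200})^r\;\le\;2^{t+r}\pi_1(2^S)\;\le\;(1+\tfrac1{200})^r .
\]
Since $\varphi t=r/100$, both bounds lie between $2^{-r/25}$ and $2^{r/25}$. Moreover $\pi_2(2^S)=p_2$ and $\pi_3(2^S)\le(\frac12+\frac1{400})^{r/2}\le p_3$.

\subsubsection{Soundness}
Let $\G$ be down-closed with $\pi_j(\G)\le\Lambda p_j$ for all $j$. Write $Z(a,b,c)$ for the probability that a term of type $(a,b,c)$ lies in $\G$. The function $Z$ is nonincreasing in each argument. Also $Z(a+1,b,c)\le Z(a,b+1,c)$, because $\lambda$ is the marginal of $\nu$. Our assumptions give
\[
Z(0,t-1,0)\le2^{r-t}\qquad\text{and}\qquad Z(0,0,r/2)\le2^{-r/5}.
\]
It suffices to prove $Z(t,0,r)\le2^{-t-2r}$, so suppose otherwise. Then $2^{-t-2r}<Z(a,b,c)\le2^{r-t}$ whenever $a+b=t-1$ and $c\le r$.

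For $a+b=t-1$ and $r/2\le c<r$, call $(a,b,c)$ \emph{good} if $Z(a,b,c)\le2^{12}Z(a,b,c+1)$. For fixed $(a,b)$, the $r/2$ ratios $Z(a,b,c)/Z(a,b,c+1)$ are at least $1$ and have product at most $2^{3r}$. So at least half of the values of $c$ are good.

\begin{claim}\label{cl:gain}
If $(a,b,c)$ is good, then $Z(a+1,b,c)\le(1-2^{-30}h\varphi)\,Z(a,b+1,c)$.
\end{claim}

\begin{proof}
Let $P$ be a random term of type $(a,b,c)$, and put $B=\{v:P\cup\{v\}\in\G\}$ and $y=\mu(B)$. Then $Z(a,b+1,c)=\E\lambda(B)$ and $Z(a+1,b,c)\le\E\nu(B\times B)$. By Lemma~\ref{lem:base},
\begin{equation}\label{eq:gain}
Z(a,b+1,c)-Z(a+1,b,c)\ge h\varphi\,\E[y(1-y)].
\end{equation}
Draw one more point $v$ from $\mu$, and let $\E^*$ be expectation conditioned on $P\cup\{v\}\in\G$. This reweights $P$ by $y/Z(a,b,c+1)$. Since $y>0$ implies $P\in\G$, goodness gives $\E^*[1/y]\le2^{12}$.

Now fix the $a$ pairs and the $b$ points drawn from $\lambda$. The $(c+1)$-tuples of points that complete them to a member of $\G$ form a symmetric set. As $\G$ is down-closed, its $\mu^{c+1}$-measure is at most $Z(0,0,r/2)\le2^{-r/5}$. Applying~\eqref{eq:ent} to this set and averaging, we get
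\[
\E^*\ln(1/y)\ge\frac{(r/5)\ln2}{c+1}\ge\frac18 .
\]
We have $\ln(1/y)\le(1-y)/\sqrt y$ on $(0,1]$. By Cauchy--Schwarz, $1/64\le\E^*[(1-y)^2]\,\E^*[1/y]$, and so $\E^*[1-y]\ge2^{-18}$. Therefore
\[
\E[y(1-y)]=Z(a,b,c+1)\,\E^*[1-y]\ge2^{-30}Z(a,b,c)\ge2^{-30}Z(a,b+1,c),
\]
and~\eqref{eq:gain} proves the claim.
\end{proof}

By averaging, some $c$ is good for at least half of the $t$ pairs $(a,b)$. Replacing the pairs by points one at a time, we obtain
\[
Z(t,0,r)\le Z(t,0,c)\le e^{-2^{-31}h\varphi t}\,Z(0,t,c)\le e^{-5r}\,2^{r-t}<2^{-t-2r}.
\]
This contradiction proves Lemma~\ref{lem:test1}.

\subsection{An Efficient Test from Two Layers}

In the preceding test, $1/p$ is a very large power of the strength. Starting from a hard graph with two layers, we can bring the power close to $1$.

\begin{lemma}\label{lem:test2}
Let $1/\zeta\ge10$ be an integer, let $\delta_0=2^{-4/\zeta}$, and let $t$ be a positive multiple of $1/\zeta$. From a $2$-layered graph $H$ one can construct, in time $|H|^{O(t)}$, a test with $p=2^{-(1+\zeta)t}$ and strength $2^{(1-5\zeta)t}$. It is complete if $H$ is $(1/\delta_0)$-sorted and sound if $H$ is $\delta_0$-connected.
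\end{lemma}

\subsubsection{Construction}
Let $\Omega=V_1\cup V_2$. For $e\in V_2$, let $N[e]$ consist of $e$ and its in-neighbors. Let $\pi_1$ be the union of the sets $N[e]$ for $t$ independent uniform vertices $e\in V_2$. Let $\pi_2$ be the set formed by $(1-\zeta)t$ independent uniform vertices of $V_1$. Put
\[
p_1=2^{-(1-\zeta)t},\qquad p_2=2^{-(1-2\zeta)t},\qquad\Lambda=2^{(1-3\zeta)t}.
\]
Note that $2^{-\zeta}\le1-2\delta_0$ and $1+2\delta_0\le2^\zeta$.

\subsubsection{Completeness}
Take $S=\{v:\hi(v)\le0\}$. By (S1), $N[e]\subseteq S$ if and only if $e\in S$. By (S2), $S$ has density between $\frac12-\delta_0$ and $\frac12+\delta_0$ in each layer. Hence $p\le\pi_1(2^S)\le p_1$ and $\pi_2(2^S)\le2^{-(1-\zeta)^2t}\le p_2$.

\subsubsection{Soundness}
For a down-closed $\G$, let $Z_\G(a)$ be the probability that the union of $a$ random sets $N[e]$ lies in $\G$. Let $Y_\G(b)$ be the corresponding probability for $b$ random vertices of $V_1$.

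\begin{claim}
For all integers $a,b\ge0$, if $Z_\G(a)>2^a\delta_0^{\,a-b+1}$ then $Y_\G(b)\ge(1-\delta_0)^b$.
\end{claim}

\begin{proof}
We use induction on $a$. If $b=0$, the hypothesis implies $\emptyset\in\G$, as required. If $a=0<b$, the hypothesis is false. So let $a,b\ge1$ and put $z=2^{a-1}\delta_0^{\,a-b+1}$. For a term $P$, the family $\G/P=\{P':P\cup P'\in\G\}$ is down-closed and shrinks as $P$ grows. Let
\[
A=\{e\in V_2:Z_{\G/N[e]}(a-1)>z\}.
\]
If $A$ has density at least $\delta_0$, its in-neighbors have density at least $1-\delta_0$ in $V_1$. Each such in-neighbor $v$ has $Z_{\G/\{v\}}(a-1)>z$, and so $Y_{\G/\{v\}}(b-1)\ge(1-\delta_0)^{b-1}$ by induction. Averaging over $v$ gives the claim. Otherwise $2z<Z_\G(a)\le z+\delta_0Z_\G(a-1)$. Then $Z_\G(a-1)>z/\delta_0$, which is the hypothesis for $(a-1,b)$.
\end{proof}

Suppose that $\pi_2(\G)\le\Lambda p_2=2^{-\zeta t}$. This is less than $(1-\delta_0)^{(1-\zeta)t}$. The claim with $a=t$ and $b=(1-\zeta)t$ gives $\pi_1(\G)\le2^t\delta_0^{\zeta t}=2^{-3t}\le p/\Lambda$. This proves Lemma~\ref{lem:test2}.

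\section{Hardness of Layered Graphs}\label{sec:layers}

The following proposition is the core of the paper.

\begin{proposition}\label{prop:lift}
Let $\delta\in(0,1)$, $k\ge2$ and $q\ge1$. Given a test of size $n_0$ and strength $\Gamma\ge10^8(kq/\delta)^2$, one can construct a $k$-layered graph in time $2^{O(\delta^{-2}k^4q^2p^{-1}\log n_0)}$. The graph is $q$-sorted if the test is complete and $\delta$-connected if the test is sound.
\end{proposition}

\subsection{Reduction}

Put
\[
\Delta=\lceil400k/\delta\rceil,\qquad\sigma=80k\Delta q,\qquad M=\lceil\sigma^2/p\rceil,\qquad m_j=\lceil\Delta/p_j\rceil .
\]
The layer $V_i$ has one vertex for each way of choosing the following entries from the lists of the test:
\begin{itemize}
\item a sequence $F$ of $M$ \emph{main terms} from $\pi_1$;
\item a sequence $R^+$ of \emph{upper probes}, consisting of $im_j$ terms from $\pi_j$ for each $j$;
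\item a sequence $R^-$ of \emph{lower probes}, consisting of $(k+1-i)m_j$ terms from $\pi_j$ for each $j$.
\end{itemize}
All layers have the same size, and the terms of a uniformly random vertex are independent. With a vertex $v$ we associate the multisets $U_v=F+R^+$ and $L_v=F+R^-$, where $+$ is the union of multisets.

For multisets of terms $X$ and $X'$, form the bipartite graph that joins $P\in X$ to $P'\in X'$ when $P'\subseteq P$. Let $\df(X,X')$ be the number of terms of $X$ left uncovered by a maximum matching. There is an arc from $u\in V_i$ to $v\in V_{i+1}$ if and only if
\[
\df(U_u,U_v)\le\Delta\qquad\text{and}\qquad\df(L_v,L_u)\le\Delta .
\]
A vertex has $O(\sigma^2/p)=O(\delta^{-2}k^4q^2/p)$ terms, which gives the stated running time.

\subsection{Completeness}

Let $S$ witness that the test is complete, and write $X(S)$ for the number of terms of $X$ contained in $S$. If a term is contained in $S$, so is any term to which it is matched. Hence
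\begin{equation}\label{eq:def}
X(S)\le X'(S)+\df(X,X').
\end{equation}
For a random vertex, $F(S)$ is binomial with $M$ trials and success probability in $[p,1/2]$. Let $\bar F$ be its mean and $\sigma_*$ its standard deviation, so that $\sigma_*\ge\sigma/\sqrt2\ge56k\Delta q$. For $v\in V_i$ define
\[
\hi(v)=\frac{U_v(S)+i\Delta-\bar F}{\sigma_*},\qquad\lo(v)=\frac{L_v(S)-i\Delta-24k\Delta-\bar F}{\sigma_*}.
\]
Property (S1) follows from~\eqref{eq:def}.

Write $\hi=f+f'$, where $f=(F(S)-\bar F)/\sigma_*$ and $f'=(R^+(S)+i\Delta)/\sigma_*$ are independent. Each of $R^+(S)$ and $R^-(S)$ is a sum of independent indicators with mean at most $k\sum_jm_jp_j\le4k\Delta$. In particular $\E f'\le1/(10q)$. By Berry--Esseen, the distribution function of $f$ is within $1/\sigma_*$ of $\Phi$, and $\Phi$ is $0.4$-Lipschitz. Conditioning on $f'$ gives
\[
|\Pr[\hi\le\theta]-\Phi(\theta)|\le0.4\,\E f'+1/\sigma_*\qquad\text{and}\qquad\Pr[\hi\in I]\le0.4|I|+2/\sigma_* ,
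\]
and these imply (S2).

By the Chernoff bound, $R^+(S)$ and $R^-(S)$ are both at most $24k\Delta$ except with probability $2\cdot2^{-24k\Delta}$. In that case $0\le\hi-\lo\le50k\Delta/\sigma_*\le1/q$ and $f'\le1$. Bernstein's inequality gives $\Pr[|f|>\tau]\le2e^{-\tau/2}$ for $\tau\ge3/2$, so $|f|\le10\ln k-1$ except with probability $4k^{-5}$. This proves (S3).

\subsection{Soundness}

Suppose that the test is sound, but that $B\subseteq V_i$ and $A\subseteq V_{i+1}$ have density at least $\delta$ and there is no arc from $B$ to $A$. For arbitrary multisets of terms $U$ and $L$, define
\[
D(U,L)=\min\Big\{\Delta,\ \min_{v\in A}\max\{\df(U,U_v),\df(L_v,L)\}\Big\}.
\]
This is an integer between $0$ and $\Delta$. It equals $0$ on the vertices of $A$ and $\Delta$ on those of $B$. Define also the family of terms to which $D$ reacts,
\[
\G(U,L)=\{P: D(U+P,L)>D(U,L)\ \text{ or }\ D(U,L+P)<D(U,L)\}.
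\]

\begin{claim}\label{cl:react}
Adding a term to $U$ increases $D$ by $0$ or $1$, and adding a term to $L$ decreases $D$ by $0$ or $1$. The family $\G(U,L)$ is down-closed. Finally, $|D(U+P,L+P)-D(U,L)|\le\mathbf 1[P\in\G(U,L)]$.
\end{claim}

\begin{proof}
Adding a vertex to a bipartite graph increases the size of a maximum matching by $0$ or $1$. This gives the first statement. If $P'\subseteq P$, then $P$ has at least the neighbors of $P'$ when they occur in the first argument of $\df$, and $P'$ has at least the neighbors of $P$ when they occur in the second. Thus $D(U+P',L)\ge D(U+P,L)$ and $D(U,L+P')\le D(U,L+P)$, which gives the second statement. The third follows from $D(U,L+P)\le D(U+P,L+P)\le D(U+P,L)$.
\end{proof}

We evaluate $D$ at a random point between the two layers. For each $j$, choose independently and uniformly integers
\[
n_j^+\in\big(im_j,(i+1)m_j\big]\qquad\text{and}\qquad n_j^-\in\big((k-i)m_j,(k+1-i)m_j\big].
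\]
Let $\mathbf n$ be the vector of these counts. Draw $n_j^+$ upper probes and $n_j^-$ lower probes from $\pi_j$ for each $j$, and draw main terms $P_1,\dots,P_M$ from $\pi_1$. Let $Y$ be the value of $D$ on the resulting pair of multisets.

Fix $\mathbf n$. By adding upper probes and deleting lower probes, we can turn the sample into a uniform vertex of $V_{i+1}$ without decreasing $D$. So $\Pr[Y=0\mid\mathbf n]\ge\delta$. The opposite changes lead to a uniform vertex of $V_i$, so $\Pr[Y=\Delta\mid\mathbf n]\ge\delta$. It follows that
\begin{equation}\label{eq:spread}
\Pr\big[\,|Y-\E[Y\mid\mathbf n]|\ge\Delta/2\,\big]\ge\delta .
\end{equation}
We shall contradict this. Let $\F_\ell$ be generated by the counts, the probes and $P_1,\dots,P_\ell$, and put $Y_\ell=\E[Y\mid\F_\ell]$. The next claim bounds the fluctuation due to the probes.

\begin{claim}\label{cl:probes}
$\E\,(Y_0-\E[Y\mid\mathbf n])^2\le6k\Delta$.
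\end{claim}

\begin{proof}
Given $\mathbf n$, apply Efron--Stein to $Y_0$, comparing it with the value obtained by deleting one probe. For an upper probe from $\pi_j$ the difference lies in $[0,1]$. Its expected square is therefore at most its expectation, which is $\psi(n_j^+)-\psi(n_j^+-1)$. Here $\psi(x)\in[0,\Delta]$ is the mean of $D$ when there are $x$ upper probes from $\pi_j$ and the other counts are fixed. Averaged over the $m_j$ consecutive values of $n_j^+$, these differences telescope to at most $\Delta/m_j$. There are at most $km_j$ such probes, so together they contribute at most $k\Delta$. Lower probes are handled in the same way, and there are at most six kinds of probes.
\end{proof}

We turn to the main terms. Let $(U,L)$ be formed from all the probes and from $P_1,\dots,P_{M-1}$, omitting the last main term, and put $\G=\G(U,L)$. For a fresh term $P$ from $\pi_j$, the probability that $D(U+P,L)>D(U,L)$ is the expected increase of $D$ when $n_j^+$ grows by one. By the same telescoping, it is at most $\Delta/m_j\le p_j$. The same holds for $L$, and hence
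\begin{equation}\label{eq:calib}
\E\,\pi_j(\G)\le2p_j\qquad\text{for all }j.
\end{equation}
Call the outcome \emph{bad} if $\pi_j(\G)>\Lambda p_j$ for some $j$. By Markov's inequality this has probability at most $6/\Lambda$. If the outcome is not bad, the soundness of the test gives $\pi_1(\G)\le p/\Lambda$.

Bad outcomes are rare, but they could still dominate a second moment, so we truncate the martingale. Let $b_\ell=\Pr[\text{bad}\mid\F_{\ell-1}]$ and $\beta=24/(\delta\Lambda)$, and define
\[
\tilde Y=\sum_{\ell=1}^M(Y_\ell-Y_{\ell-1})\,\mathbf 1[b_\ell\le\beta].
\]
By Doob's maximal inequality, $\max_\ell b_\ell>\beta$ with probability at most $\delta/4$. Outside this event, $\tilde Y=Y-Y_0$.

\begin{claim}\label{cl:main}
$\E\,\tilde Y^2\le200\sigma^2/(\delta\Gamma)$.
\end{claim}

\begin{proof}
Fix $\ell$ and condition on $\F_{\ell-1}$. The multisets $\{P_{\ell+1},\dots,P_M\}$ and $\{P_\ell,\dots,P_{M-1}\}$ have the same law. So when $P_\ell$ takes the value $P$, the value of $Y_\ell$ is $\E[D(U+P,L+P)\mid\F_{\ell-1}]$, where $P$ is treated as a constant. By Claim~\ref{cl:react}, this differs from $\E[D(U,L)\mid\F_{\ell-1}]$ by at most
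\[
g(P)=\Pr[P\in\G\mid\F_{\ell-1}].
\]
Thus $\Var(Y_\ell\mid\F_{\ell-1})\le\E_{P\sim\pi_1}g(P)^2$.

Write $g=g_0+g_1$, where $g_1$ is the contribution of the bad outcomes. Then $g_0\le1$ and $g_1\le\min\{b_\ell,g\}$, so $g^2\le2g_0+2b_\ell g$. Since $\E_{P\sim\pi_1}g_0(P)\le p/\Lambda$, we obtain
\[
\Var(Y_\ell\mid\F_{\ell-1})\le2p/\Lambda+2b_\ell\,\E[\pi_1(\G)\mid\F_{\ell-1}].
\]
The summands of $\tilde Y$ are orthogonal, because $b_\ell$ is $\F_{\ell-1}$-measurable. Using~\eqref{eq:calib}, $Mp\le2\sigma^2$ and $\Gamma=\Lambda p/p_1\le\Lambda$, we conclude that
\[
\E\,\tilde Y^2\le M\Big(\frac{2p}\Lambda+4\beta p_1\Big)\le2\sigma^2\Big(\frac2\Gamma+\frac{96}{\delta\Gamma}\Big)\le\frac{200\sigma^2}{\delta\Gamma}.\qedhere
\]
\end{proof}

The event in~\eqref{eq:spread} implies that $\max_\ell b_\ell>\beta$, or $|Y_0-\E[Y\mid\mathbf n]|\ge\Delta/4$, or $|\tilde Y|\ge\Delta/4$. By Claims~\ref{cl:probes} and~\ref{cl:main} and Chebyshev's inequality, its probability is at most
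\[
\frac\delta4+\frac{96k}\Delta+\frac{3200\,\sigma^2}{\delta\Gamma\Delta^2}\le\frac{3\delta}4 .
\]
This contradicts~\eqref{eq:spread} and proves Proposition~\ref{prop:lift}.

\subsection{Proof of Theorem~\ref{thm:main}}

Choose a small constant $\zeta$ with $1/\zeta\ge10$ an integer, and let $\delta_0=2^{-4/\zeta}$. Apply Proposition~\ref{prop:lift}, with two layers and parameters $\delta_0$ and $1/\delta_0$, to a test from Lemma~\ref{lem:test1} of sufficient constant strength. In polynomial time this gives a $2$-layered graph that is $(1/\delta_0)$-sorted if the formula is satisfiable and $\delta_0$-connected otherwise.

Apply Lemma~\ref{lem:test2} to this graph, with the least admissible $t$ for which the strength is at least $10^8(kq/\delta)^2$. The resulting test has
\[
1/p=O\big((kq)^{2(1+\zeta)/(1-5\zeta)}\big)\qquad\text{and}\qquad\log n_0=O(\log(kq)\log n).
\]
A second application of Proposition~\ref{prop:lift} gives the required graph. For $\zeta$ small enough in terms of $\epsilon$, the logarithm of the running time is $O(k^4q^2p^{-1}\log n_0)=O((k^6q^4)^{1+\epsilon}\log n)$. \qed

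\section{Scheduling Problems}\label{sec:sched}

Fix a small $\epsilon>0$. We use Theorem~\ref{thm:main} with $\delta=1/10$ and $k=\lceil(\log n)^{1/\epsilon}\rceil\ge10$, and with $q\in\{1,k\}$. The reduction then takes time $2^{\operatorname{polylog} n}$. Replacing each vertex by $10k$ twins preserves both cases of the theorem, so we assume that $10k$ divides $N$. In the soundness case we use the following property:
\begin{equation}\label{eq:expand}
\text{any $N/10$ vertices of $V_{i+1}$ have more than $9N/10$ in-neighbors in $V_i$.}
\end{equation}

\subsection{Related Machines}

\begin{proof}[Proof of Theorem~\ref{thm:related}]
We follow the reduction of Bazzi and Norouzi-Fard~\cite{BN}, with a smaller ratio between speeds. Take $q=1$ and $b=k^3$.
\begin{itemize}
\item Each vertex of $V_i$ becomes $b^{2(k-i)}$ jobs of size $b^i$. For each arc $(u,v)$, all jobs of $u$ precede all jobs of $v$.
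\item For each $i$ there is a group of $(N/k)b^{2(k-i)}$ machines of speed $b^i$.
\end{itemize}
The total size of the jobs of $V_i$ is $w_i=Nb^{2k-i}$. Group $i$ has total speed $w_i/k$, and groups $i,\dots,k$ together have speed at most $2w_i/k$.

\emph{Completeness.} Let $K=\lceil10k\ln k\rceil+1$. Let the class of a vertex $v$ be $\lceil k\hi(v)\rceil$, truncated to the range $[-K,K]$. By (S1), classes do not decrease along arcs. By (S2) and (S3), each class has at most $N/k$ vertices in each layer. Run the jobs of class $x$ of $V_i$ on group $i$, one job per machine, in the unit time slot ending at $x+K+i$. This schedule is feasible, uses no preemption, and has makespan $O(k\log k)$.

\emph{Soundness.} Consider a schedule, possibly preemptive, of makespan at most $k^2$. Machines in groups below $i$ can process at most a fraction $k^2/b\le1/10$ of any job of $V_i$. Let $s_i$ be the first time by which $N/10$ vertices of $V_i$ have started a job. Let $e_i$ be the first time by which more than $9N/10$ of them have finished all their jobs. By~\eqref{eq:expand}, $e_i\le s_{i+1}$.

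At least $8N/10$ vertices of $V_i$ are processed entirely within $[s_i,e_i]$. So groups $i,\dots,k$ perform at least $0.7w_i$ work in this interval, and $e_i-s_i\ge0.35k$. Hence every schedule has makespan at least $0.35k^2$.

The gap is $\Omega(k/\log k)$. Since $\log m\le\log N+O(k\log k)=O(k^{6+7\epsilon})$, the gap exceeds $(\log m)^{1/6-\epsilon}$ for large $n$.
\end{proof}

\subsection{Uniform Delays}

\begin{proof}[Proof of Theorem~\ref{thm:delay}]
Take $q=k$. The jobs are the vertices, the arcs are the precedence constraints, the delay is $c=N/10$, and there are as many machines as jobs.

\emph{Completeness.} For a job with $\lo(v)\le\hi(v)$, consider the interval $[\lo(v),\hi(v)]$, and call it short if its length is at most $1/k$. Call the multiples of $2/k$ grid points. We use four phases, each divided into clusters.
\begin{enumerate}
\item The jobs with $\lo(v)>\hi(v)$ form one cluster.
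\item The jobs with a short interval containing no grid point form one cluster for each gap of the grid.
\item The jobs with a short interval containing a grid point form one cluster for each grid point.
\item The remaining jobs form one cluster.
\end{enumerate}
By (S1), every predecessor of a job lies in an earlier phase or in the same cluster. By (S2) and (S3), a cluster has at most $2N$ jobs in the second phase and at most $N$ in the other phases. Run each cluster on its own machine in topological order, and wait $c$ time units between phases. The makespan is at most $5N+3c=53c$.

\emph{Soundness.} Divide time into half-open windows of length $c$. A machine starts at most $c$ jobs in a window. Also, two jobs joined by an arc that start in the same window run on the same machine. Let $T_i$ be the first window by the end of which at least $N/2$ jobs of $V_i$ have started. We show that $T_{i+1}>T_i$.

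Suppose not. By~\eqref{eq:expand} and the choice of $T_i$, fewer than $N/10$ jobs of $V_{i+1}$ start before window $T_i$. So more than $4N/10$ of them start in this window. As $c=N/10$, the machines can be split into two sets, each of which starts at least $N/10$ of these jobs. By~\eqref{eq:expand}, more than $8N/10$ jobs of $V_i$ have a successor in this window on both sets of machines. None of them can start in the window itself, so they all start earlier. This contradicts the choice of $T_i$.

The makespan is therefore at least $(k-1)c$, and the gap is $\Omega(k)$. Since $\log c=O(k^{10+11\epsilon})$, the gap exceeds $(\log c)^{1/10-\epsilon}$ for large $n$.
\end{proof}

\end{document}
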